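\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,indentfirst}
\usepackage[all]{xy}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{Theor}{Theorem}[subsection]
\newtheorem{Lemma}[Theor]{Lemma}
\newtheorem{Prop}[Theor]{Proposition}
\newtheorem{Cor}[Theor]{Corollary}
\newtheorem{Def}[Theor]{Definition}
\newtheorem{Ex}[Theor]{Example}
\newtheorem{Rem}[Theor]{Remark}
\newtheorem*{Rem*}{Remark}
\newtheorem*{Conv*}{Conventions}
\newtheorem*{Plan}{Plan of the proof}

\newcommand{\Tr}{\operatorname{\sf Tr}}
\newcommand{\LT}{\operatorname{\sf LT}}
\newcommand{\Hom}{\operatorname{\sf Hom}}
\newcommand{\iHom}{\operatorname{\underline{\sf Hom}}}
\newcommand{\Fix}{\operatorname{\sf Fix}}
\newcommand{\Fr}{\operatorname{\sf Fr}}
\newcommand{\Id}{\operatorname{\sf Id}}
\newcommand{\Spec}{\operatorname{\sf Spec}}
\newcommand{\D}{{\sf D}}
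\newcommand{\DD}{\mathbb D}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{{\bfseries Deligne's fixed point conjecture for $p$-adic coefficients}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Consider a correspondence $U\leftarrow C\to U$ of quasi-projective varieties over a finite field, with proper first leg and quasi-finite second leg, which acts on a holonomic complex of arithmetic $\mathscr D$-modules with Frobenius structure. We prove that after a twist by a sufficiently high power of Frobenius its trace on compactly supported cohomology is the sum of its traces on the stalks at the fixed points. This is the $p$-adic form of Deligne's conjecture. It applies to all overconvergent $F$-isocrystals, and the bound on the power of Frobenius is explicit. The main step is a descent theorem for an affine blow-up, which we obtain by showing that the obstruction is a perverse object whose class in the Grothendieck group is zero.
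\end{abstract}
\tableofcontents

\section*{Introduction}
The Grothendieck--Lefschetz formula computes the trace of Frobenius on the compactly supported cohomology of an $\ell$-adic sheaf as a sum of traces on stalks. For other endomorphisms such a formula is false: the translation $x\mapsto x+1$ of the affine line has Lefschetz number $1$ and no fixed points. The general Lefschetz--Verdier formula \cite[Expos\'e III]{SGA5} explains the discrepancy by local terms on a compactification, but these terms are hard to compute, even at isolated fixed points. Deligne conjectured that the difficulty disappears after composing with a high power of Frobenius: the boundary should contribute nothing, and each remaining local term should be a trace on a stalk. For $\ell$-adic sheaves this was proved by Pink \cite{Pink} assuming resolution of singularities and by Fujiwara \cite{Fuj} in general. Varshavsky \cite{Var} found another proof, which gives an explicit bound. The theorem is now a basic tool for computing traces of Hecke operators.

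This paper deals with the conjecture at $\ell=p$. Here lisse sheaves are replaced by overconvergent $F$-isocrystals, and constructible complexes by holonomic complexes of arithmetic $\mathscr D$-modules. The trace formula for Frobenius itself goes back to \'Etesse and Le Stum \cite{ELS}. For correspondences, Mieda \cite{Mieda} treated rigid cohomology of smooth varieties with constant coefficients, and Takata \cite{Takata} obtained a version for $p^n$-torsion \'etale sheaves under additional hypotheses. There are also versions for motivic sheaves, due to Jin \cite{Jin} and to Feng and Khan \cite{FK}, but a general $F$-isocrystal is not known to come from a motive. To our knowledge the case of general $p$-adic coefficients has remained open.

We settle it for quasi-projective varieties. Let $U$ be such a variety over $k=\overline{\mathbb F}_q$, defined over $\mathbb F_q$, and let
$$\xymatrix{U & C \ar[l]_-{c_1}\ar[r]^-{c_2} & U}$$
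be a correspondence with $c_1$ proper and $c_2$ quasi-finite. Let $F$ be a holonomic complex on $U$ with morphisms $\varphi\colon\Fr^*F\to F$ and $u\colon c_{2!}c_1^*F\to F$. They induce endomorphisms $\Phi$ and $\Gamma_c(u)$ of the complex $\Gamma_c(U,F)$. Theorem \ref{thm:main} says that
$$
\Tr\big(\Gamma_c(u)\circ\Phi^n\big)=\sum_{\Fr^n(c_1(y))=c_2(y)}\Tr\Big(F_{c_2(y)}\xrightarrow{\ \varphi^n\ }F_{c_1(y)}\xrightarrow{\ u_y\ }F_{c_2(y)}\Big)
$$
as soon as $q^n>d$, where $d$ is an explicit integer which depends only on the correspondence and its compactification. The varieties may be singular, and there is no restriction on the ramification or on the slopes of $F$.

Fujiwara's proof uses the \'etale topology of rigid spaces. Varshavsky's uses specialization to the normal cone and the K\"unneth formula for nearby cycles. Our argument needs neither. Besides the six operations it relies on two facts which are known for arithmetic $\mathscr D$-modules: Artin vanishing, and the equality of the classes of $j_!P$ and $j_*P$ in the Grothendieck group when $j$ is the complement of a hypersurface.

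\paragraph*{Plan of the paper.} In the first section we list the properties of arithmetic $\mathscr D$-modules that we use and recall how the trace of $u$ splits into local terms. Namely, on a projective variety $X$ the morphism $u$ is encoded by a cohomology class of $\DD F\boxtimes F$ supported on $C$, and the local terms are read off from the restriction of this class to the diagonal.

In the second section we compute this restriction near a subvariety towards which the correspondence contracts. The new ingredient is theorem \ref{thm:descent}. Let $g_1,g_2$ be functions on a variety $Y$, and let $N$ be a complex whose $!$-restriction to $\{g_1=0\}$ and $*$-restriction to $\{g_2=0\}$ vanish. Then for the affine blow-up
$$\xymatrix{V=\{g_2=t\,g_1\}\subset Y\times\mathbb A^1 \ar[r]^-{\pi} & Y}$$
the morphism $N\to\pi_*\pi^*N$ is an isomorphism. We apply this to $Y=X\times X$. The diagonal lifts to $V$, while on $V$ the part of a contracting correspondence lying over the centre becomes disconnected from the rest. As a result the local term we want to kill factors through a zero group.

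In the last section we state the formula, give an example and two corollaries, and deduce the formula from the fact that a Frobenius twist contracts both towards the boundary and towards every fixed point.

\begin{Rem*}
Several ideas below are taken from earlier work. The notion of a contracting correspondence, the $\ell$-adic prototype of theorem \ref{thm:local} and the deduction of the conjecture from it are Varshavsky's \cite{Var}, following Fujiwara \cite{Fuj}. Separating a correspondence from the diagonal by a blow-up of the product appears in \cite{Pink}. The estimate for an extension by $!$ at $0$ and by $*$ at $\infty$, used in the proof of theorem \ref{thm:descent}, is the one behind Deligne's fibre functor on $\mathbb G_m$, see \cite{Katz}. Subsection \ref{sec:traces} is the formalism of \cite[Expos\'e III]{SGA5}; in the language of \cite{LZ} it expresses the dualizability of the pair $(X,F)$ and the functoriality of categorical traces.
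\end{Rem*}

\begin{Conv*}\
\\
1) The field $k$ is algebraically closed. A variety is a quasi-projective $k$-scheme, possibly reducible or non-reduced. Points are closed points.
\\
2) All functors are derived. We write $f^*,f_*$ for the functors denoted by $f^+,f_+$ in the literature on arithmetic $\mathscr D$-modules, and $\Gamma,\Gamma_c$ for the two direct images to $\Spec k$. The monoidal unit is $\one$, and $F_x:=x^*F$.
\\
3) The trace of an endomorphism of a complex of vector spaces is the alternating sum of its traces on cohomology.
\end{Conv*}

\section{Sheaf theories and traces}

\subsection{Sheaf theories}
It is convenient to isolate what we need in the following

\begin{Def}\label{def:theory}
A {\bfseries sheaf theory} with coefficients in a field $K$ assigns to a variety $X$ a closed symmetric monoidal triangulated $K$-linear category $\D(X)$, and to a morphism $f$ adjoint pairs of exact functors $(f^*,f_*)$ and $(f_!,f^!)$, compatibly with composition, so that the following holds.
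\begin{itemize}
\item[(S1)] The functor $f^*$ is symmetric monoidal, $f_!=f_*$ for proper $f$, and $f^!=f^*$ for open immersions. Base change and the projection formula hold for $f_!$, and for proper $f$ they are given by the morphisms defined by adjunction. For a closed immersion $i$ with open complement $j$ there are distinguished triangles
$$j_!j^*\to\Id\to i_*i^*,\qquad i_*i^!\to\Id\to j_*j^*.$$
The category $\D(\Spec k)$ is the bounded derived category of finite-dimensional $K$-vector spaces, and an object all of whose stalks vanish is zero.
\item[(S2)] The functor $\DD=\iHom(-,a^!K)$, where $a\colon X\to\Spec k$, is an involution which exchanges $f^*$ and $f^!$. There are isomorphisms $\DD(F\boxtimes G)\simeq\DD F\boxtimes\DD G$.
\item[(S3)] Each $\D(X)$ has a bounded t-structure $(\D^{\le0},\D^{\ge0})$. The objects of its heart, called {\bfseries perverse}, have finite length. Restriction to an open subvariety and direct image from a closed subvariety are t-exact. For an affine morphism $f$ the functor $f_*$ is right t-exact and $f_!$ is left t-exact.
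\item[(S4)] If $j$ is the inclusion of the locus where a regular function on $X$ is invertible and $P$ is perverse, then $[j_!P]=[j_*P]$ in the Grothendieck group of $\D(X)$.
\end{itemize}
\end{Def}

The example we are interested in is provided by the work of Berthelot, Caro, Tsuzuki and Abe.

\begin{Theor}[\cite{Abe}, \cite{AC1}, \cite{AC2}]\label{thm:padic}
Let $k$ have characteristic $p$, and let $K$ be a complete discretely valued field of characteristic zero with residue field $k$, equipped with a lift of a power of Frobenius. Let $\D(X)=D^b_{\rm hol}(X/K)$ be the category of holonomic complexes of arithmetic $\mathscr D$-modules of \cite[\S1.1]{Abe}, which is generated by the overholonomic modules admitting a Frobenius structure. Then $\D$ is a sheaf theory.
\end{Theor}

Properties (S1)--(S3) are found in \cite[\S1]{AC1}, \cite[\S1]{AC2} and \cite[\S\S1.1--1.3]{Abe}; the perverse objects are the holonomic modules. Property (S4) comes from Beilinson's construction \cite{Bei}, carried out for arithmetic $\mathscr D$-modules in \cite[\S2]{AC2}. It gives perverse objects $\Xi(P)$, $\Psi(P)$ and exact sequences
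$$0\to j_!P\to\Xi(P)\to\Psi(P)\to0,\qquad 0\to\Psi(P)\to\Xi(P)\to j_*P\to0.$$
No Tate twists appear here, because a Frobenius structure is not part of the data of an object of $\D(X)$.

\begin{Rem}
Constructible $\overline{\mathbb Q}_\ell$-complexes form a sheaf theory as well, and so do holonomic algebraic $\mathscr D$-modules in characteristic zero, with irregular singularities allowed. Sections 1 and 2 apply to them without change.
\end{Rem}

From now on we fix a sheaf theory. Note that by (S1) the category $\D(X)$ does not see nilpotents. We will need two standard consequences of the axioms.

\begin{Lemma}\label{lem:basic}
Let $i\colon Z\to X$ be a closed immersion with open complement $j$.
\\
1) If $i^!A=0$, then $(i\times\Id)^!(A\boxtimes B)=0$ for every object $B$ on any variety.
\\
2) Suppose that $Z$ is locally given by one equation. Then $j_!$ and $j_*$ are t-exact and $i^*\D^{\ge0}\subset\D^{\ge-1}$. If $P$ is perverse, then $i^!P$ lies in degrees $0$ and $1$, and $i_*\mathcal H^0(i^!P)$ is a subobject of $P$. Here $\mathcal H^n$ is cohomology for the t-structure.

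\begin{proof}
1) By (S2) the dual of this object is $i^*\DD A\boxtimes\DD B$, and $i^*\DD A=0$.

2) The functors $j_!$ and $j_*$ are respectively right and left t-exact, being adjoint to $j^*$. Since $j$ is affine, both are t-exact. The remaining claims follow from the two triangles in (S1).
\end{proof}
\end{Lemma}

\subsection{Traces of cohomological correspondences}\label{sec:traces}

\begin{Def}\label{def:corr}
Let $c=(c_1,c_2)\colon C\to X\times Y$ be a morphism of varieties, $F\in\D(X)$ and $G\in\D(Y)$. A {\bfseries cohomological correspondence} is a morphism $u\colon c_{2!}c_1^*F\to G$. If $c_1$ is proper, it induces
$$\xymatrix{\Gamma_c(u)\colon\Gamma_c(X,F)\ar[r] & \Gamma_c(X,c_{1*}c_1^*F)\simeq\Gamma_c(Y,c_{2!}c_1^*F)\ar[r]^-{u} & \Gamma_c(Y,G).}$$
If a point $y\in C$ is isolated in its $c_2$-fibre, then by base change $F_{c_1(y)}$ is a direct summand of the stalk of $c_{2!}c_1^*F$ at $c_2(y)$, so that $u$ induces a morphism $u_y\colon F_{c_1(y)}\to G_{c_2(y)}$. When $X=Y$ we write $\Fix(c):=C\times_{X\times X}X$ for the preimage of the diagonal $\Delta$.
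\end{Def}

\begin{Def}\label{def:supports}
For a proper morphism $c\colon C\to Y$ and $M\in\D(Y)$ define the group of {\bfseries classes supported on $C$} as
$$H_C(Y,M):=\Hom(c_*\one_C,M).$$
\end{Def}

This is a cohomological functor of $M$, and the unit $\one_Y\to c_*\one_C$ gives a map $H_C(Y,M)\to H^0\Gamma(Y,M)$ which forgets the supports. The following properties are immediate from (S1).
\begin{itemize}
\item[(H1)] If $\beta\subset C$ is open and closed, then $H_\beta(Y,M)$ is a direct summand of $H_C(Y,M)$. We write $\alpha_\beta$ for the corresponding component of a class $\alpha$.
\item[(H2)] For $f\colon Y'\to Y$ and $C'=C\times_YY'$ we have $H_{C'}(Y',M')=H_C(Y,f_*M')$. The unit $M\to f_*f^*M$ therefore gives a pullback $f^*\colon H_C(Y,M)\to H_{C'}(Y',f^*M)$, which is transitive and compatible with (H1).
\item[(H3)] If $c(C)$ lies in a closed subvariety on which the $!$-restriction of $M$ vanishes, then $H_C(Y,M)=0$.
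\item[(H4)] If $c(C)$ lies in an open subvariety $Y^\circ$, then $H_C(Y,M)=H_C(Y^\circ,M)$.
\end{itemize}

For the rest of this subsection $X$, $Y$ and $C$ are projective. For $F\in\D(X)$, evaluation followed by the counit $a_*a^!K\to K$ gives a morphism $e_F\colon\Gamma(X,\DD F\otimes F)\to K$, and by adjunction $e_F$ induces a bijection
\begin{equation}\label{eq:dual}
\Hom(M,\DD F)\simeq\Hom\big(\Gamma(X,M\otimes F),K\big).
\end{equation}
For a closed immersion $i\colon Z\to X$ it follows that $\DD(i^*F)=i^!\DD F$, and that $e_{i^*F}$ is the composite
\begin{equation}\label{eq:pairing}
\Gamma(Z,i^!\DD F\otimes i^*F)\simeq\Gamma(X,i_*i^!\DD F\otimes F)\longrightarrow\Gamma(X,\DD F\otimes F)\xrightarrow{\ e_F\ }K.
\end{equation}
Let $p_1,p_2$ be the projections of $X\times Y$ and let $G\in\D(Y)$. To a morphism $\alpha\colon M\to\DD F\boxtimes G$ we attach
$$\kappa(\alpha)\colon\ p_{2*}(M\otimes p_1^*F)\xrightarrow{\ \alpha\ }p_{2*}\big((\DD F\otimes F)\boxtimes G\big)\simeq\Gamma(X,\DD F\otimes F)\otimes G\xrightarrow{\ e_F\ }G.$$
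Being built from base change and projection morphisms, $\kappa$ commutes with pullback along any $Y'\to Y$.

\begin{Prop}\label{prop:kappa}
The map $\kappa\colon\Hom(M,\DD F\boxtimes G)\to\Hom(p_{2*}(M\otimes p_1^*F),G)$ is bijective.

\begin{proof}
As a functor of $M$, the target is represented by $T(G):=\iHom(p_1^*F,p_2^!G)$. So $\kappa$ is a morphism $\DD F\boxtimes G\to T(G)$ of exact functors of $G$, and it suffices to show that it is an isomorphism over $X\times\{y\}$ for every point $y\in Y$. By the first triangle in (S1) we may assume that either $G$ is supported at $y$ or $G_y=0$. In the first case adjunction and base change reduce us to $Y=\Spec k$, where the claim is (\ref{eq:dual}). In the second case (S2) gives an abstract isomorphism $T(G)\simeq\DD(F\boxtimes\DD G)\simeq\DD F\boxtimes G$, so both objects restrict to zero on $X\times\{y\}$.
\end{proof}
\end{Prop}

For $M=c_*\one_C$ we have $p_{2*}(M\otimes p_1^*F)\simeq c_{2*}c_1^*F$. Hence every cohomological correspondence $u$ has a unique class
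$$[u]\in H_C(X\times Y,\DD F\boxtimes G)\qquad\text{with}\qquad\kappa([u])=u.$$

\begin{Def}
Let $X=Y$ and $F=G$. For an open and closed subset $\beta\subset\Fix(c)$ define the {\bfseries local term} $\LT_\beta(u)\in K$ as the image of $(\Delta^*[u])_\beta$ under
$$\xymatrix{H_\beta(X,\DD F\otimes F)\ar[r] & H^0\Gamma(X,\DD F\otimes F)\ar[r]^-{e_F} & K.}$$
\end{Def}

\begin{Prop}[Lefschetz--Verdier formula]\label{prop:LV}
We have $\Tr(\Gamma_c(u))=\sum_{\beta\in\pi_0(\Fix(c))}\LT_\beta(u)$.

\begin{proof}
Forgetting the supports of $[u]$, we get a class $\alpha$ of degree zero in
$$\Gamma(X\times X,\DD F\boxtimes F)\simeq\Gamma(X,\DD F)\otimes\Gamma(X,F).$$
By (\ref{eq:dual}) the two factors are dual to each other under the pairing $e_F\circ\Delta^*$. Since $\kappa$ is natural in $M$, the morphism $\kappa(\alpha)$ is the composite $p_{2*}p_1^*F\to c_{2*}c_1^*F\to F$. Its source is $\Gamma(X,F)\otimes\one_X$, and its adjoint is $\Gamma_c(u)$. On the other hand, by the definition of $\kappa$ this adjoint is contraction with the tensor $\alpha$. The trace of such a contraction is the value $e_F(\Delta^*\alpha)$ of the pairing on $\alpha$, and this is the sum of the local terms.
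\end{proof}
\end{Prop}

\section{Traces of contracting correspondences}

\subsection{Descent along an affine blow-up}
Let $g_1,g_2$ be regular functions on a variety $Y$. For $r=1,2$ denote by $i_r\colon Y_r\to Y$ the zero locus of $g_r$ and by $j_r$ its complement. Consider
$$\xymatrix{V:=\{(y,t)\in Y\times\mathbb A^1\ :\ g_2(y)=t\,g_1(y)\}\ar[r]^-{\pi} & Y.}$$

\begin{Theor}\label{thm:descent}
If $N\in\D(Y)$ satisfies $i_1^!N=0$ and $i_2^*N=0$, then $N\to\pi_*\pi^*N$ is an isomorphism.

\begin{proof}
The hypotheses say that $N\simeq j_{1*}j_1^*N$ and $N\simeq j_{2!}j_2^*N$. By lemma \ref{lem:basic} they are inherited by all $\mathcal H^n(N)$, so we may assume that $N$ is perverse. Let $Q$ be the cone of $N\to\pi_*\pi^*N$. We will show that $Q$ lies in $\D^{\le0}$, that $[Q]=0$, and that $Q$ lies in $\D^{\ge0}$. This is enough, since an object of finite length with zero class in the Grothendieck group is zero.

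\smallskip
{\itshape Step 1: $Q\in\D^{\le0}$.} Compactify $\pi$ to
$$\xymatrix{W:=\{(y,[s_1:s_2])\in Y\times\mathbb P^1\ :\ s_1g_2(y)=s_2g_1(y)\}\ar[r]^-{\rho} & Y,}$$
so that $V=\{s_1\ne0\}$ and $t=s_2/s_1$. Let $s\colon\{s_1=0\}\to W$ be the complement of $V$. Then $\rho\circ s$ is identified with the closed immersion $i_1$.

The morphism $\rho$ is an isomorphism over $\{g_2\ne0\}$, and $N$ vanishes on $\{g_2=0\}$. This has two consequences. First, $\rho^*N$ is the extension by zero of a perverse object from the locus $\{g_2\ne0\}\subset W$, hence is perverse by lemma \ref{lem:basic}. Second, $N\simeq\rho_*\rho^*N$ by proper base change. Applying $\rho_*$ to the second triangle in (S1) for the immersion $s$, we get
$$Q\simeq i_{1*}(s^!\rho^*N)[1].$$
By lemma \ref{lem:basic} this object lies in $\D^{\le0}$.

\smallskip
{\itshape Step 2: $[Q]=0$.} Put $P:=\pi^*N$, which is perverse by step 1, and $S:=Y_1\cap Y_2$. The zero locus of $g_1$ on $V$ is $S\times\mathbb A^1$. Denote its inclusion by $e$ and its complement by $b$, and set $R:=e^!P$. We have a triangle
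\begin{equation}\label{eq:triangle}
e_*R\longrightarrow P\longrightarrow b_*b^*P.
\end{equation}
As $g_2$ vanishes on $S\times\mathbb A^1$, we have $P\simeq b_!b^*P$. So $[e_*R]=0$ by (S4).

The composite $\pi\circ b$ is identified with $j_1$. Thus $\pi_*b_*b^*P\simeq j_{1*}j_1^*N$, and the composite $N\to\pi_*P\to\pi_*b_*b^*P$ is an isomorphism. Applying $\pi_*$ to (\ref{eq:triangle}), we find that
\begin{equation}\label{eq:Q}
Q\simeq\pi_*e_*R,
\end{equation}
and in particular $[Q]=0$.

\smallskip
{\itshape Step 3: the restriction of $R$ to the zero section $z\colon S\to S\times\mathbb A^1$ lies in $\D^{\ge0}$.} By lemma \ref{lem:basic} the object $R$ lies in degrees $0$ and $1$, and $z^*(\mathcal H^1(R)[-1])\in\D^{\ge0}$. It remains to treat $\mathcal H^0(R)$. The same lemma gives an exact sequence of perverse objects
$$0\longrightarrow e_*\mathcal H^0(R)\longrightarrow P\longrightarrow P'\longrightarrow0.$$
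Restrict it to the hypersurface $V_0:=\{t=0\}\subset V$. The function $g_2$ vanishes on $V_0$, so $P|_{V_0}=0$, and therefore
$$(e_*\mathcal H^0(R))|_{V_0}\simeq P'|_{V_0}[-1]\in\D^{\ge0}.$$
The left-hand side is the direct image of $z^*\mathcal H^0(R)$ under a closed immersion. Hence $z^*\mathcal H^0(R)\in\D^{\ge0}$.

\smallskip
{\itshape Step 4: $Q\in\D^{\ge0}$.} Consider the diagram
$$\xymatrix{
S\times\mathbb A^1\ar[dr]_-{h} & S\times\mathbb G_m\ar[l]_-{v}\ar[r]^-{v'} & S\times(\mathbb P^1\setminus\{0\})\ar[dl]^-{h'}\\
& S &
}$$
By (\ref{eq:Q}) it suffices to prove that $h_*R\in\D^{\ge0}$. There is a triangle
$$h_*v_!v^*R\longrightarrow h_*R\longrightarrow z^*R,$$
whose last term lies in $\D^{\ge0}$ by step 3. To estimate the first term, take the $*$-extension of $v_!v^*R$ to $S\times\mathbb P^1$. It vanishes on $S\times\{0\}$ and restricts to $v'_*v^*R$ on the complement, so it is also the extension by zero of $v'_*v^*R$. Pushing it forward to $S$, we obtain
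$$h_*v_!v^*R\simeq h'_!v'_*v^*R.$$
Now $v^*R\in\D^{\ge0}$, the functor $v'_*$ is t-exact, and $h'_!$ is left t-exact because $h'$ is affine. So the first term lies in $\D^{\ge0}$ as well.
\end{proof}
\end{Theor}

\begin{Rem}\label{rem:bundles}
The theorem is local on $Y$. It therefore holds also when $g_1,g_2$ are sections of line bundles $L_1,L_2$, and $V$ is given by the equation $g_2=t\,g_1$ in the total space of $L_1^{-1}\otimes L_2$.
\end{Rem}

\subsection{Calculating the local terms}
Let $c\colon C\to X\times X$ be a proper morphism, and let $i\colon Z\to X$ be a closed subscheme with open complement $j$. Denote by $I_1,I_2\subset\mathcal O_C$ the ideals of $c_1^{-1}(Z)$ and $c_2^{-1}(Z)$, and put
$$C_Z:=c^{-1}(Z\times Z),\qquad \beta:=\Fix(c)\cap C_Z.$$

\begin{Def}\label{def:contracting}
We say that $c$ is {\bfseries contracting towards $Z$} if $I_1^m\subset I_2^{m+1}$ for some $m\ge1$. We say that it is {\bfseries contracting near $Z$} if this inclusion holds on $c^{-1}(X^\circ\times X^\circ)$ for some open neighbourhood $X^\circ$ of $Z$.
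\end{Def}

If $c$ is contracting towards $Z$, then $c_2^{-1}(Z)=C_Z$ as sets. Moreover, $I_1$ and $I_2$ generate the same ideal $I$ on $\Fix(c)$, and $I^m=I^{m+1}$. By Nakayama's lemma $I^m$ vanishes near $\beta$, so $\beta$ is open and closed in $\Fix(c)$. It follows that if $c$ is only contracting near $Z$, then $C_Z$ is open and closed in $c_2^{-1}(Z)$, and $\beta$ is still open and closed in $\Fix(c)$.

We begin with the following vanishing statement.

\begin{Prop}\label{prop:vanishing}
Let $c$ be contracting towards $Z$, and let $A,B\in\D(X)$ with $i^*B=0$. Then $(\Delta^*\alpha)_\beta=0$ for every $\alpha\in H_C(X\times X,A\boxtimes B)$.

\begin{proof}
Let $\sigma\colon\widetilde X\to X$ be the blow-up of $Z$. The base change of $c$ to $\widetilde X\times\widetilde X$ is contracting towards $\sigma^{-1}(Z)$, and its fixed scheme is $\Fix(c)\times_X\widetilde X$. As $A\otimes B$ vanishes on $Z$, proper base change gives $A\otimes B\simeq\sigma_*\sigma^*(A\otimes B)$. So $\sigma^*$ is injective on $H_\beta(X,A\otimes B)$ by (H2). Replacing $\alpha$ by $(\sigma\times\sigma)^*\alpha$, we may assume that $Z$ is the zero scheme of a section $f$ of a line bundle $L$.

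The morphism $A\to j_*j^*A$ becomes an isomorphism after tensoring with $B$, so we may also assume that $i^!A=0$. Then $N:=A\boxtimes B$ has zero $!$-restriction to $Z\times X$ by lemma \ref{lem:basic}, and zero $*$-restriction to $X\times Z$.

Take $m$ as in definition \ref{def:contracting}. Let $\pi\colon V\to X\times X$ be the morphism of remark \ref{rem:bundles} for the sections $g_r=p_r^*f^m$ of $L_r=p_r^*L^m$. On the diagonal $L_1=L_2$ and $g_1=g_2$, so setting $t=1$ defines a lift $\delta\colon X\to V$ of $\Delta$. Thus we have cartesian squares
$$\xymatrix{
\Fix(c)\ar[r]\ar[d] & C_V\ar[r]\ar[d] & C\ar[d]^-{c}\\
X\ar[r]^-{\delta} & V\ar[r]^-{\pi} & X\times X.
}$$
Let $E\subset C_V$ be the preimage of $C_Z$. As a set it is the zero locus of $g_2$, and we claim that it is open. Indeed, trivialize $L_1$ and $L_2$ near a point of $E$. The inclusion $I_1^m\subset I_2^{m+1}$ shows that in the local ring of $C_V$ at this point $g_1=\varepsilon g_2$ for some $\varepsilon$ in the maximal ideal. The equation of $V$ then reads $(1-t\varepsilon)g_2=0$, so $g_2=0$ in this ring.

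The preimage of $E$ in $\Fix(c)$ is $\beta$. Hence $(\Delta^*\alpha)_\beta=\delta^*\big((\pi^*\alpha)_E\big)$. But the class $(\pi^*\alpha)_E$ belongs to
$$H_E(V,\pi^*N)=H_{C_Z}(X\times X,\pi_*\pi^*N)=H_{C_Z}(X\times X,N)=0,$$
where the three equalities are (H2), theorem \ref{thm:descent} and (H3) respectively.
\end{proof}
\end{Prop}

For a general $B$ the class $(\Delta^*\alpha)_\beta$ can be computed on $Z$. Set $A':=i_*i^!A$ and $A'':=j_*j^*A$. By (H2) there are natural maps
\begin{align*}
\lambda\colon\ & H_{C_Z}(Z\times Z,i^!A\boxtimes i^*B)=H_{C_Z}(X\times Z,A'\boxtimes i^*B)\longrightarrow H_{C_Z}(X\times Z,A\boxtimes i^*B),\\
\mu\colon\ & H_\beta(Z,i^!A\otimes i^*B)=H_\beta(X,A'\otimes B)\longrightarrow H_\beta(X,A\otimes B).
\end{align*}
By lemma \ref{lem:basic} and (H3) we have
\begin{equation}\label{eq:zero}
H_{C_Z}(X\times Z,A''\boxtimes i^*B[n])=0\quad\text{for all }n,
\end{equation}
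so $\lambda$ is bijective.

\begin{Prop}\label{prop:restriction}
Let $c$ be contracting towards $Z$, let $A,B\in\D(X)$ and $\alpha\in H_C(X\times X,A\boxtimes B)$. Define $\alpha_Z$ by $\lambda(\alpha_Z)=(\Id\times i)^*\alpha$. Then
$$(\Delta^*\alpha)_\beta=\mu(\Delta^*\alpha_Z).$$

\begin{proof}
Let $\nu\colon M\to A\boxtimes B$ be a fibre of the composite $A\boxtimes B\to A''\boxtimes B\to A''\boxtimes i_*i^*B$. The octahedral axiom gives a triangle
$$\xymatrix{A'\boxtimes B\ar[r]^-{\theta} & M\ar[r] & A''\boxtimes j_!j^*B}$$
in which $\nu\circ\theta$ is the natural morphism. The last term vanishes on $X\times Z$, so $\theta$ restricts to an isomorphism there.

By (H2) and (\ref{eq:zero}) the group $H_C(X\times X,A''\boxtimes i_*i^*B)$ is zero. Hence $\alpha=\nu(\widetilde\alpha)$ for some $\widetilde\alpha\in H_C(X\times X,M)$. Applying proposition \ref{prop:vanishing} to the image of $\widetilde\alpha$ in $H_C(X\times X,A''\boxtimes j_!j^*B)$, we see that
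$$(\Delta^*\widetilde\alpha)_\beta=\theta(w)\quad\text{for some}\quad w\in H_\beta(X,A'\otimes B)=H_\beta(Z,i^!A\otimes i^*B).$$
In particular $(\Delta^*\alpha)_\beta=\mu(w)$. Next, $(\Id\times i)^*\widetilde\alpha=\theta(w')$ for a unique class $w'$. Applying $\nu$ gives $\lambda(w')=(\Id\times i)^*\alpha$, so $w'=\alpha_Z$.

Now restrict $\widetilde\alpha$ to the diagonal copy of $Z$, where its support is $\beta$. Doing so through $\Delta(X)$ gives $\theta(w)$, and doing so through $X\times Z$ gives $\theta(\Delta^*\alpha_Z)$. Since $\theta$ is an isomorphism on this copy of $Z$, we conclude that $w=\Delta^*\alpha_Z$.
\end{proof}
\end{Prop}

Suppose now that $X$ is projective, that $c$ is contracting near $Z$, and that $u\colon c_{2*}c_1^*F\to F$ is a cohomological correspondence. By base change $i^*u$ is a cohomological correspondence from $F$ to $i^*F$ supported on $c_2^{-1}(Z)$. Its component on the open and closed subset $C_Z$ is a cohomological correspondence from $i^*F$ to itself supported on $C_Z\to Z\times Z$. We denote it by $u_Z$.

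\begin{Theor}\label{thm:local}
In this situation we have
$$\LT_\beta(u)=\Tr\big(\Gamma_c(u_Z)\big).$$

\begin{proof}
Apply proposition \ref{prop:restriction} over $X^\circ$ to $A=\DD F$, $B=F$ and $\alpha=[u]$. By (H4) the groups of classes supported on $C_Z$ or on $\beta$ are the same for $X^\circ$ and for $X$. We obtain a class
$$\alpha_Z\in H_{C_Z}\big(Z\times Z,\DD(i^*F)\boxtimes i^*F\big)$$
such that $\lambda(\alpha_Z)$ is the $C_Z$-component of $(\Id\times i)^*[u]$, and such that $(\Delta^*[u])_\beta=\mu(\Delta^*\alpha_Z)$.

Since $\kappa$ commutes with pullback in the second variable, $\kappa(\lambda(\alpha_Z))=u_Z$. By (\ref{eq:pairing}) we have $\kappa(\lambda(\alpha_Z))=\kappa(\alpha_Z)$. Thus $\alpha_Z=[u_Z]$. Using (\ref{eq:pairing}) once more, we get
$$\LT_\beta(u)=e_F\big(\mu(\Delta^*[u_Z])\big)=e_{i^*F}\big(\Delta^*[u_Z]\big).$$
The right-hand side is the sum of all local terms of $u_Z$, and proposition \ref{prop:LV} finishes the proof.
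\end{proof}
\end{Theor}

\section{Deligne's conjecture}

\begin{Conv*} Throughout this section the setting is as follows.
\\
1) We take $k=\overline{\mathbb F}_q$. The sheaf theory is arbitrary; the case of interest is that of theorem \ref{thm:padic}.
\\
2) The variety $U$ is defined over $\mathbb F_q$, and $\Fr\colon U\to U$ is its $k$-linear $q$-Frobenius. We fix a morphism of varieties $c\colon C\to U\times U$ with $c_1$ proper and $c_2$ quasi-finite, and put $c^{(n)}:=(\Fr^n\circ c_1,c_2)$.
\\
3) We fix $F\in\D(U)$ with morphisms $u\colon c_{2!}c_1^*F\to F$ and $\varphi\colon\Fr^*F\to F$. No compatibility between them is required. We write $\varphi^n\colon(\Fr^n)^*F\to F$ for the $n$-th iterate of $\varphi$, and $\Phi$ for the endomorphism of $\Gamma_c(U,F)$ induced by $\varphi$.
\\
4) We choose a projective compactification $X$ of $U$ defined over $\mathbb F_q$, with reduced boundary $\partial X$. We also choose a projective variety $\overline C$ which contains $C$ as a dense open subscheme and to which $c$ extends, as $\bar c\colon\overline C\to X\times X$. Let $J_r\subset\mathcal O_{\overline C}$ be the ideal of $\bar c_r^{\,-1}(\partial X)$.
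\end{Conv*}

\subsection{Statement of the trace formula}
Since $c_1$ is proper, $C$ is closed in $\bar c_1^{\,-1}(U)$, and hence equal to it. It follows that $\bar c_2^{\,-1}(\partial X)\subset\bar c_1^{\,-1}(\partial X)$ as sets. The fibres of $c_2$ have bounded length, so the following definition makes sense.

\begin{Def}\label{def:d}
Let $d\ge1$ be the least integer such that $J_1^d\subset J_2$ and $\mathfrak m_y^d\subset\mathfrak m_{c_2(y)}\mathcal O_{C,y}$ for every point $y\in C$.
\end{Def}

\begin{Theor}[Deligne's conjecture]\label{thm:main}
If $q^n>d$, then $\Fix(c^{(n)})$ is finite and
\begin{equation}\label{eq:main}
\Tr\big(\Gamma_c(u)\circ\Phi^n\big)=\sum_{y\in\Fix(c^{(n)})}\Tr\Big(F_{c_2(y)}=F_{\Fr^n(c_1(y))}\xrightarrow{\ \varphi^n\ }F_{c_1(y)}\xrightarrow{\ u_y\ }F_{c_2(y)}\Big).
\end{equation}
\end{Theor}

An overconvergent $F$-isocrystal $E$ on a smooth variety over $\mathbb F_q$ gives, after extension of scalars, an object of $D^b_{\rm hol}(U/K)$ with an isomorphism $\varphi$. This construction commutes with inverse images (\cite{CT}, \cite{Abe}), and $\Gamma_c(U,E)$ computes the rigid cohomology of $E$ with compact supports \cite{AL}. We use these identifications below.

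\begin{Ex}
Let $p$ be odd and $U=\mathbb A^1$. Fix a nontrivial character $\psi\colon\mathbb F_q\to K^\times$, and let $\psi_n$ be its composite with the trace from $\mathbb F_{q^n}$. Let $E$ be the inverse image under $x\mapsto x^2$ of the Dwork isocrystal with trace functions $\psi_n$. It is wildly ramified at infinity. In the two cases below $d=1$, so the theorem applies to all $n\ge1$.
\begin{itemize}
\item For the identity correspondence it says that $\Tr(\Phi^n)$ is the Gauss sum $G_n=\sum_{x\in\mathbb F_{q^n}}\psi_n(x^2)$.
\item Let $c_1(x)=-x$ and $c_2(x)=x$, with the tautological $u$. The solutions of $x^{q^n}=-x$ are $0$ and the square roots of the non-squares of $\mathbb F_{q^n}$. So the right-hand side of (\ref{eq:main}) is
$$1+2\sum_{a\text{ non-square}}\psi_n(a)=-G_n.$$
This agrees with the left-hand side. Indeed, the invariants of the involution on the cohomology of $E$ form the cohomology of the Dwork isocrystal, which vanishes, so the involution acts by $-1$.
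\end{itemize}
\end{Ex}

\begin{Cor}
Let $U$ be smooth and $c_2$ \'etale. Let $E$ be an overconvergent $F$-isocrystal defined over $\mathbb F_q$, and let $b\colon c_1^*E\to c_2^*E$ be a morphism of isocrystals. Denote by $T_b$ the induced operator on cohomology. Then for $q^n>d$ we have
$$\sum_r(-1)^r\Tr\big(T_b\circ\Phi^n\ \big|\ H^r_{{\rm rig},c}(U,E)\big)=\sum_{y\in\Fix(c^{(n)})}\Tr\big(b_y\circ\varphi^n\ \big|\ E_{c_2(y)}\big).$$

\begin{proof}
As $c_2$ is \'etale, $c_2^!=c_2^*$. Take for $u$ the adjoint of $b$, so that $T_b=\Gamma_c(u)$ and $u_y=b_y$.
\end{proof}
\end{Cor}

\begin{Cor}[Comparison of $p$-adic and $\ell$-adic traces]
Let $(F,\varphi,u)$ be a $p$-adic triple and $(F',\varphi',u')$ an $\ell$-adic triple for the same correspondence $c$, with $\varphi$ and $\varphi'$ invertible. Embed the two coefficient fields into a common field. Suppose that for all large $n$ the two triples have the same summand in (\ref{eq:main}) at every point of $\Fix(c^{(n)})$. Then
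$$\Tr\big(\Gamma_c(u)\circ\Phi^n\big)=\Tr\big(\Gamma_c(u')\circ\Phi'^n\big)\qquad\text{for all }n\in\mathbb Z.$$
In particular, the untwisted traces of $u$ and $u'$ are equal.

\begin{proof}
The morphism $\Fr$ is finite and bijective, so $F\to\Fr_*\Fr^*F$ is an isomorphism by proper base change. Hence $\Phi$ is invertible, and so is $\Phi'$. By the Cayley--Hamilton theorem the difference of the two sides satisfies a linear recurrence whose characteristic polynomial has nonzero constant term. By theorem \ref{thm:main} this difference vanishes for large $n$, and therefore it vanishes for all $n$.
\end{proof}
\end{Cor}

\subsection{Proof of the trace formula}

\begin{Plan}
Fix $n$ with $q^n>d$, and put $\gamma:=(\Fr^n\circ\bar c_1,\bar c_2)\colon\overline C\to X\times X$. Let $\overline F$ be the extension of $F$ by zero to $X$. As $\gamma_1^{-1}(U)=C$, the object $\gamma_{2*}\gamma_1^*\overline F$ is the extension by zero of $c_{2!}c_1^*(\Fr^n)^*F$. So the composite
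$$\xymatrix{c_{2!}c_1^*(\Fr^n)^*F\ar[r]^-{\varphi^n} & c_{2!}c_1^*F\ar[r]^-{u} & F}$$
extends by zero to a cohomological correspondence $\bar u\colon\gamma_{2*}\gamma_1^*\overline F\to\overline F$. By construction
$$\Gamma_c(\bar u)=\Gamma_c(u)\circ\Phi^n\qquad\text{and}\qquad\bar u_y=u_y\circ\varphi^n\quad\text{for }y\in C.$$
By proposition \ref{prop:LV} the left-hand side of (\ref{eq:main}) is the sum of the local terms of $\bar u$. We will evaluate all of them by theorem \ref{thm:local}.
\end{Plan}

The geometric input is the following

\begin{Prop}\label{prop:frobenius}
The correspondence $\gamma$ is contracting near $\partial X$ and near every point $x\in U$.
\end{Prop}

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $\beta_\partial$ and $\beta_x$ be the parts of $\Fix(\gamma)$ lying over $\partial X$ and over a point $x\in U$. By proposition \ref{prop:frobenius} they are open and closed in $\Fix(\gamma)$. They are disjoint and cover it, so only finitely many of them are nonempty. Each $\beta_x$ lies in a fibre of $c_2$, and their union is $\Fix(c^{(n)})$. Hence this set is finite.

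The restriction of $\overline F$ to $\partial X$ is zero, so theorem \ref{thm:local} for $Z=\partial X$ gives $\LT_{\beta_\partial}(\bar u)=0$. For $Z=\{x\}$ the correspondence $\bar u_Z$ is supported on the finite set $\beta_x$ and acts on $F_x$ by $\sum_{y\in\beta_x}\bar u_y$. So the same theorem gives
$$\LT_{\beta_x}(\bar u)=\sum_{y\in\beta_x}\Tr(u_y\circ\varphi^n).$$
Adding up the local terms, we obtain (\ref{eq:main}).
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:frobenius}]
Since $k$ is perfect, the pullback of any local function under $\Fr^n$ is a $q^n$-th power. Consequently, if $Z$ is a reduced closed subvariety of $X$, then the ideal of $(\Fr^n)^{-1}(Z)$ is contained in the $q^n$-th power of its radical. Below $I_1,I_2$ are the ideals of definition \ref{def:contracting} for $\gamma$.

Take first $Z=\partial X$, which is its own set-theoretic preimage under $\Fr$. Then $I_1\subset J_1^{q^n}$ and $I_2=J_2$, so by definition \ref{def:d}
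$$I_1^d\subset J_1^{dq^n}\subset I_2^{q^n}\subset I_2^{d+1}.$$

Now take $Z=\{x\}$ with $x\in U$. Let $X^\circ$ be obtained from $U$ by deleting the finitely many points of $\gamma_1(c_2^{-1}(x))$ other than $x$. Then $\gamma^{-1}(X^\circ\times X^\circ)$ is contained in $C$. Let $y$ be one of its points. If $c_2(y)\ne x$, then $I_2$ is the unit ideal at $y$ and there is nothing to check. If $c_2(y)=x$, then also $\gamma_1(y)=x$ by the choice of $X^\circ$. In $\mathcal O_{C,y}$ we then have $I_1\subset\mathfrak m_y^{q^n}$ and $\mathfrak m_y^d\subset I_2$, and so again
$$I_1^d\subset\mathfrak m_y^{dq^n}\subset I_2^{q^n}\subset I_2^{d+1}.$$
\end{proof}

\end{document}
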